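\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\id}{\mathrm{id}}

\title[Scalar curvature rigidity for continuous maps]{Scalar Curvature Rigidity for Continuous Area Non-Increasing Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Llarull's rigidity theorem for continuous maps which do not increase the Hausdorff measure of surfaces, in all dimensions $n\geq3$. Earlier results required the map to be Lipschitz, whereas the area condition implies no modulus of continuity. We also obtain Listing's scale-invariant version of the theorem for such maps. The proof combines spin geometry with geometric measure theory.
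\end{abstract}

\maketitle

\section{Introduction}

A lower bound for the scalar curvature limits the size of a manifold, where size is measured by areas of surfaces. The model statement is due to Llarull \cite{Ll}. Let $(M,g)$ be a closed connected spin manifold of dimension $n>2$ with scalar curvature $R_g\geq n(n-1)$. Then every smooth area non-increasing map of non-zero degree from $M$ to the unit sphere $S^n$ is an isometry.

Gromov \cite{Gr} asked whether the map has to be smooth. For $1$-Lipschitz maps, this was settled by Cecchini, Hanke, and Schick \cite{CHS} in even dimensions, and by Lee and Tam \cite{LT} and B\"ar \cite{Ba} in all dimensions. Extensions to singular manifolds appear in \cite{CHSS,Sch}. Area non-increasing maps are also considered in \cite{CHS}, but they are still assumed to be Lipschitz.

The area condition itself requires no derivatives. Let $\HH^2$ denote two-dimensional Hausdorff measure. We call a continuous map $f\colon(M,g)\to S^n$ \emph{area non-increasing} if
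\[
\HH^2(f(D))\leq \operatorname{area}_g(D)
\]
for every smoothly embedded closed two-dimensional disc $D\subset M$. To our knowledge, it has been open whether a map of this kind with non-zero degree even forces $\min R_g\leq n(n-1)$. Our main result gives the full rigidity statement.

\begin{Theorem}\label{thmA}
Let $n>2$. Let $M$ be a closed, connected spin manifold of dimension $n$, and let $g$ be a smooth metric on $M$ with $R_g\geq n(n-1)$. Suppose that $f\colon M\to S^n$ has the following properties:
\begin{itemize}
\item $f$ is continuous,
\item $f$ has non-zero degree,
\item $f$ is area non-increasing.
\end{itemize}
Then $f$ is a Riemannian isometry.
\end{Theorem}

\begin{Example}
A Lipschitz map with $\|\Lambda^2df\|\leq1$ almost everywhere is area non-increasing. Indeed, the inequality holds for almost every translate of a small disc in a chart, and the area of Lipschitz maps is lower semicontinuous. For smooth metrics on closed manifolds, Theorem~\ref{thmA} therefore contains the Lipschitz results quoted above.
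\end{Example}

\begin{Example}
Let $\gamma\colon\R\to S^n$ be a curve whose image is $\HH^2$-null, such as a Koch curve. For every continuous function $u$ on $M$, the map $\gamma\circ u$ is area non-increasing. Maps of this form can be inserted into any area non-increasing map on an open set where it is constant. So an area non-increasing map need not be H\"older continuous or weakly differentiable, and it may send segments to curves of infinite length.
\end{Example}

We deduce Theorem~\ref{thmA} from a scale-invariant statement, which for smooth maps is due to Listing \cite{Li}.

\begin{Theorem}\label{thmB}
Let $n>2$. Let $M$ be a closed, connected spin manifold of dimension $n$, and let $g$ be a smooth metric on $M$ with $R_g>0$. Put $\rho=\frac{R_g}{n(n-1)}$. Suppose that $f\colon M\to S^n$ is a continuous map of non-zero degree such that
\begin{equation}\label{hyp}
\HH^2(f(D))\leq\int_D\rho
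\end{equation}
for every smoothly embedded closed two-dimensional disc $D\subset M$. Then $\rho$ is constant, and $f\colon(M,\rho g)\to S^n$ is a Riemannian isometry.
\end{Theorem}

In the setting of Theorem~\ref{thmA} we have $\rho\geq1$, so Theorem~\ref{thmB} applies. It shows that $f$ multiplies areas by the constant $\rho$. Hence $\rho=1$, and Theorem~\ref{thmA} follows.

\begin{Remark}
Both theorems fail for $n=2$, since $S^2$ has many area-preserving homeomorphisms. We do not address the spin assumption. It has recently been removed for smooth $1$-Lipschitz maps, but its removal is open for smooth area non-increasing maps, see \cite{WWXZ}.
\end{Remark}

One cannot simply mollify $f$. Every linear map of rank one is area non-increasing, so the area condition is lost under averaging. Nor can one pull back the connection on the spinor bundle of $S^n$, because parallel transport along the image of a segment is not defined.

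Instead, we approximate $f$ by Lipschitz maps on finite two-dimensional complexes, with the sharp area bound on every face at once (Appendix~\ref{appB}). Parallel transport along the edges produces a smooth bundle with connection on $M$, by a construction familiar from the theory of almost flat bundles \cite{CGM}. This bundle is isomorphic to the topological pull-back, although we have no area control on cells of dimension three or more. A limit of harmonic spinors then shows that $M$ has constant curvature. In odd dimensions, we take products with long circles and extract a spinor on a single slice, following Llarull \cite{Ll} and B\"ar, Brendle, Hanke, and Wang \cite{BBHW}.

The limiting connection contains no derivative of $f$, so a separate argument is needed to identify the map. We use its holonomy to show that the image of each great $2$-sphere supports a stationary varifold of mass $4\pi$. This forces $f$ to be a projective transformation.

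\section{Proof of Theorem~\ref{thmB}: rigidity of the metric}\label{sec2}

Let $M$, $g$, $\rho$, and $f$ be as in Theorem~\ref{thmB}. Unless stated otherwise, $C$ denotes a constant that depends only on $(M,g)$. Norms of linear maps are operator norms.

\subsection{Areas of geodesic triangles}

For a continuous map $\varphi$ from a $\sigma$-compact metric space $B$ to $S^n$, we put
\[
\mu(\varphi|_B)=\int_{S^n}\#\big(B\cap\varphi^{-1}(y)\big)\,d\HH^2(y).
\]
The integrand is a Borel function. For a Lipschitz map $\psi$ on a surface, $\Area(\psi)$ denotes the integral of its Jacobian.

\begin{Lemma}\label{mult}
If $B$ is a $\sigma$-compact subset of a smoothly embedded surface in $M$, then $\mu(f|_B)\leq\int_B\rho$. In particular, $f$ maps geodesic segments to $\HH^2$-null sets.
\end{Lemma}

\begin{proof}
By monotone convergence, we may assume that $B$ is compact. Choose smooth triangulations of the surface with mesh tending to $0$. Let $\mathcal B_k$ be the set of triangles of the $k$-th triangulation that meet $B$. Each triangle lies in a smooth disc of slightly larger area, so it satisfies \eqref{hyp}. Moreover,
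\[
\#\big(B\cap f^{-1}(y)\big)\leq\liminf_{k\to\infty}\sum_{\Delta\in\mathcal B_k}1_{f(\Delta)}(y).
\]
The assertion follows from Fatou's lemma.
\end{proof}

Fix $r_0>0$ less than one tenth of the convexity radius of $M$. For a finite set $W\subset M$, let $K(W)$ be the simplicial complex whose simplices are the subsets of $W$ with at most three elements and diameter less than $r_0$. We define a continuous map $\kappa\colon K(W)\to M$ as follows. Each edge is sent to the minimizing geodesic between its vertices. Each face $\sigma$ is sent to the geodesic cone from one vertex over the opposite side. For every triple of points we fix, once and for all, an apex which minimizes the integral of $\rho$ over the cone. We denote this integral by $a(\sigma)$.

If the vertices of $\sigma$ lie on one short geodesic, then $\kappa(\sigma)$ is a segment and $a(\sigma)=0$. Otherwise, $\kappa|_\sigma$ is injective, and its image minus the apex lies in a smoothly embedded surface. In both cases, Lemma~\ref{mult} gives
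\begin{equation}\label{mu_a}
\mu(f\circ\kappa|_\sigma)\leq a(\sigma)\leq C\operatorname{diam}(\kappa(\sigma))^2.
\end{equation}
The number $a(\sigma)$ depends continuously on the vertices. If these are $x$, $\exp_x(sv)$, and $\exp_x(sw)$, then
\begin{equation}\label{asymp}
a(\sigma)=\tfrac12\rho(x)\,|v\wedge w|\,s^2+o(s^2)\qquad\text{as }s\to0.
\end{equation}

\subsection{The twisting bundle}

If $n$ is even, let $T$ be a point, let $N=n$, and let $h\colon S^n\times T\to S^N$ be the identity. If $n$ is odd, let $T=S^1$ and $N=n+1$. By \cite[Lemma~2.3]{BBHW}, there is then a smooth map $h\colon S^n\times T\to S^N$ of degree $\pm1$ such that each $h(\cdot,t)$ is $1$-Lipschitz.

Let $E_0^+$ and $E_0^-$ be the half-spinor bundles of $S^N$. Their curvatures satisfy $\|F(v,w)\|=\frac12|v\wedge w|$, and the numbers $\langle\mathrm{ch}(E_0^\pm),[S^N]\rangle$ are $1$ and $-1$ in some order. Let $\E$ be the pull-back of one of these two bundles under $h$, and let $\E^t$ be its restriction to $S^n\times\{t\}$. Then
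\begin{equation}\label{Fbound}
\|F^{\E^t}(v,w)\|\leq\tfrac12|v\wedge w|\qquad\text{for all }t\in T.
\end{equation}

The next result is our substitute for pulling back the connection of $\E$.

\begin{Proposition}\label{discrete}
Let $W\subset M$ be finite, and let $\eta>0$. There are a Lipschitz map $\psi\colon K(W)\to S^n$ and a smooth Hermitian bundle $E$ over $M\times T$ with a unitary connection, with the following properties. Here $E^t$ is the restriction of $E$ to $M\times\{t\}$.
\begin{itemize}
\item[(i)] The map $\psi$ is uniformly $\eta$-close to $f\circ\kappa$, and $\Area(\psi|_\sigma)\leq\mu(f\circ\kappa|_\sigma)+\eta$ for every face $\sigma$.
\item[(ii)] The curvature of $E^t$ is bounded by $C$ for every $t$.
\item[(iii)] For every $t$, there are unitary isomorphisms $\iota_x\colon\E^t_{\psi(x)}\to E^t_x$, $x\in W$, such that
\[
\|P_{yx}\,\iota_x-\iota_y\,U_{yx}\|\leq\eta
\]
for every edge $e$ from $x$ to $y$. Here $P_{yx}$ is parallel transport in $E^t$ along $\kappa|_e$, and $U_{yx}$ is parallel transport in $\E^t$ along $\psi|_e$.
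\item[(iv)] The bundle $E$ is isomorphic to $(f\times\id)^*\E$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $\eps>0$ be small, and let $\N\subset M$ be a maximal $\eps$-separated set. Choose smooth real functions $\chi_z$, $z\in\N$, supported in $B(z,2\eps)$, with $\sum_z\chi_z^2=1$ and $|d\chi_z|\leq C/\eps$. Divide the geodesic of each edge of $K(W)$ into at most $C/\eps$ segments of length at most $\eps$. Let $V$ consist of $W$, $\N$, and all division points.

We apply Theorem~\ref{approx} to $f\circ\kappa\colon K(V)\to S^n$ with error $\delta=\min\{\eta,\eps^3\}$. This gives a Lipschitz map $\psi$ on $K(V)$ whose restriction to $K(W)$ satisfies (i). Define $U_{yx}$ as in (iii) for all edges of $K(V)$, and put $U_{xx}=1$. These maps depend smoothly on $t$. By \eqref{mu_a}, \eqref{Fbound}, and Lemma~\ref{stokes}, every face $\sigma=\{x,y,z\}$ of $K(V)$ satisfies
\begin{equation}\label{cocycle}
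\|U_{xz}U_{zy}U_{yx}-1\|\leq\tfrac12\big(a(\sigma)+\delta\big).
\end{equation}

Embed $\E$ isometrically in a trivial bundle with fiber $\mathbb C^L$, and extend each $U_{yx}$ by zero to an endomorphism of $\mathbb C^L$. Let $Q(x,t)$ be the self-adjoint endomorphism of $(\mathbb C^L)^{\N}$ with blocks
\[
Q(x,t)_{zz'}=\chi_z(x)\,\chi_{z'}(x)\,U_{zz'}.
\]

To analyze $Q$, fix $t\in T$ and $p\in V$. On the ball $B(p,2\eps)$, only the points $z\in\N\cap B(p,4\eps)$ contribute, and there are at most $C$ of them. We identify each $\E^t_{\psi(z)}$ with $\E^t_{\psi(p)}$ by means of $U_{zp}$. These identifications do not depend on $x$. By \eqref{mu_a} and \eqref{cocycle}, they turn each $U_{zz'}$ into $1+O(\eps^2)$. Let $Q_0(x)$ be the orthogonal projection onto $\chi(x)\otimes\E^t_{\psi(p)}$, where $\chi=(\chi_z)_z$. Then
\[
\|Q-Q_0\|\leq C\eps^2,\qquad\|d(Q-Q_0)\|\leq C\eps,\qquad\|dQ_0\|\leq C/\eps
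\]
on $B(p,2\eps)$, where $d$ is the derivative along $M$.

Let $\Pi$ be the spectral projection of $Q$ for the eigenvalues greater than $\frac12$. Writing $\Pi$ as a contour integral of the resolvent, we see that it is smooth on $M\times T$ and that
\begin{equation}\label{Pi}
\|\Pi-Q_0\|\leq C\eps^2,\qquad\|d(\Pi-Q_0)\|\leq C\eps
\end{equation}
on $B(p,2\eps)$. We define $E$ to be the image of $\Pi$, equipped with the projected connection.

The curvature of $E^t$ is $\Pi\,d\Pi\wedge d\Pi\,\Pi$. The corresponding expression for $Q_0$ vanishes, because $\chi$ is a real unit vector and hence the sections $\chi\otimes v$ are parallel. By \eqref{Pi}, the two expressions differ by at most $C$. This proves (ii).

For $p\in V$, the map $j_pv=(\chi_z(p)U_{zp}v)_z$ is an isometry from $\E^t_{\psi(p)}$ onto the image of $Q_0(p)$. Let $\iota_p$ be the unitary factor of $\Pi(p)j_p\colon\E^t_{\psi(p)}\to E^t_p$. Then $\|\iota_p-j_p\|\leq C\eps^2$.

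Now let $q\in V$ with $d(p,q)\leq\eps$. Parallel sections along the geodesic from $p$ to $q$ solve $\xi'=[\Pi',\Pi]\xi$. By \eqref{Pi}, the coefficient differs from $[Q_0',Q_0]$ by at most $C\eps$. So $P_{qp}\iota_pv$ differs from $\chi(q)\otimes v$ by at most $C\eps^2|v|$. By \eqref{cocycle}, the same is true of $j_qU_{qp}v$. Consequently,
\[
\|P_{qp}\,\iota_p-\iota_q\,U_{qp}\|\leq C\eps^2.
\]
We compose these estimates along the division points $x=p_0,\dots,p_m=y$ of an edge of $K(W)$. The faces $\{x,p_k,p_{k+1}\}$ have $a=0$. Thus \eqref{cocycle} shows that $U_{p_mp_{m-1}}\cdots U_{p_1p_0}$ differs from $U_{yx}$ by at most $m\delta$. The total error is at most $C\eps$, and (iii) follows if $\eps$ is small.

It remains to prove (iv). For $c\in S^n$ and $s\in[0,1]$, define $H_{c,s}(\exp_cv)=\exp_c(sv)$ for $|v|<1$. This map is $1$-Lipschitz on $B(c,1)$. For $x\in M$, let $K_x$ be the subcomplex of $K(V)$ spanned by $\N\cap\overline{B}(x,2\eps)$. Since $f$ is uniformly continuous, we have $\psi(K_x)\subset B(f(x),1)$ for all $x$ once $\eps$ is small.

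Define $Q^s(x,t)$ by the same formula as $Q(x,t)$, but with parallel transport along the edges of $H_{f(x),s}\circ\psi|_{K_x}$. Then $Q^s(x,t)$ is continuous in $(x,t,s)$. Since $H_{f(x),s}$ does not increase areas, \eqref{cocycle} remains valid on $K_x$. Therefore $Q^s(x,t)$ is always within $C\eps^2$ of an orthogonal projection. Its spectral subspaces for the eigenvalues greater than $\frac12$ thus form a continuous vector bundle over $M\times T\times[0,1]$. For $s=1$, this bundle is $E$. For $s=0$, its fiber at $(x,t)$ is $\chi(x)\otimes\E^t_{f(x)}$. This proves (iv).
\end{proof}

Let $S$ be the spinor bundle of $M$, and let $\mathcal D^t$ be the Dirac operator on $S\otimes E^t$.

\begin{Lemma}\label{kernel}
For some $t\in T$, the operator $\mathcal D^t$ has a non-trivial kernel. If $n$ is even, then the kernel contains a non-zero section of $S^+\otimes E$ for one choice of $\E$, and a non-zero section of $S^-\otimes E$ for the other choice. Which case occurs does not depend on $W$ and $\eta$.
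\end{Lemma}

\begin{proof}
Since $R_g>0$, the $\hat A$-genus of $M\times T$ vanishes. By property (iv) and the Atiyah--Singer index theorem \cite[Chapter~III]{LM}, the Dirac operator of $M\times T$ twisted by $E$ has index $\pm\deg f$. The two choices of $\E$ give opposite signs. This settles the case of even $n$.

Let $n$ be odd, and equip $M\times S^1$ with the metric $g+r^2g_{S^1}$. Let $\tau$ be the unit vector field along the circles. The square of the twisted Dirac operator is the sum of three terms. The first acts on each slice as two copies of $(\mathcal D^t)^2$, and the second is $\nabla_\tau^*\nabla_\tau\geq0$. The third involves only the curvature components $F^E(\cdot,\tau)$. It is bounded by $C_E/r$, where $C_E$ is independent of $r$. Since the index is non-zero, some $(\mathcal D^t)^2$ has an eigenvalue at most $C_E/r$. The lowest eigenvalue is continuous in $t\in S^1$, so the assertion follows as $r\to\infty$.
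\end{proof}

\subsection{Passage to the limit}

Let $W_1\subset W_2\subset\cdots$ be any finite sets whose union is dense in $M$. Choose $\eta_j>0$ so small that $\eta_j$ times the number of simplices of $K(W_j)$ tends to $0$. Proposition~\ref{discrete} gives maps $\psi_j$ and bundles $E_j$. Lemma~\ref{kernel} gives parameters $t_j$ and harmonic sections $\Phi_j$ with $\|\Phi_j\|_{L^2}=1$.

By (iv), all the bundles $E_j^{t_j}$ can be identified with one Hermitian bundle over $M$, which we now call $E$. Let $A_j$ be the resulting connections on $E$. Their curvatures are uniformly bounded. Fix $p>n$. By Uhlenbeck's weak compactness theorem \cite{Uh}, after passing to a subsequence and applying gauge transformations, $A_j$ converges weakly in $W^{1,p}$ to a connection $A$. In particular, the convergence is uniform.

The sections $\Phi_j$ are then bounded in $W^{1,2}$. A subsequence converges in $L^2$ to a non-zero section $\Phi$ which is harmonic with respect to $A$. By elliptic regularity, $\Phi\in W^{2,p}$.

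Property (iii) has the following consequence.
\begin{itemize}
\item[$(*)$] Let $\gamma$ be a closed geodesic polygon. Suppose that, for all large $j$, we have $\gamma=\kappa\circ\gamma_j$ for a closed edge path $\gamma_j$ in $K(W_j)$ without repeated edges. Then the holonomy of $\E^{t_j}$ along $\psi_j\circ\gamma_j$ converges, up to unitary equivalence, to the holonomy of $A$ along $\gamma$.
\end{itemize}

Let $F$ be the curvature of $A$. We regard $F$ as a linear map on bivectors, and we let $e_i\wedge e_j$ act on spinors by $e_i\cdot e_j$ for $i\neq j$.

\begin{Proposition}\label{parallel}
The section $\Phi$ is parallel. At almost every point of $M$, we have $F(\omega)\Phi=\frac12\rho\,\omega\cdot\Phi$ for all bivectors $\omega$.
\end{Proposition}

\begin{proof}
Let $\sigma$ be a face of some $K(W_k)$. By $(*)$, property (i), \eqref{mu_a}, and Lemma~\ref{stokes}, the holonomy $U$ of $A$ around the corresponding geodesic triangle satisfies $\|U-1\|\leq\frac12a(\sigma)$. By continuity, this holds for all small geodesic triangles.

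Since $p>n$, the connection form of $A$ is differentiable almost everywhere, and its derivative agrees with the weak derivative. Let $x$ be such a point. Comparing $A$ with its first-order Taylor polynomial, we find that the holonomy around the triangle with vertices $x$, $\exp_x(sv)$, $\exp_x(sw)$ is $1\pm\frac12s^2F(v,w)+o(s^2)$. Together with \eqref{asymp}, this gives
\[
\|F(v,w)\|\leq\tfrac12\rho\,|v\wedge w|
\]
almost everywhere.

The integrated Weitzenb\"ock formula \cite[Chapter~II, Theorem~8.17]{LM} extends by approximation to connections of class $W^{1,p}$. Since $R_g=n(n-1)\rho$, it reads
\[
0=\int_M|\nabla\Phi|^2+\int_M\sum_{i<j}\Big\langle\Big(\frac\rho2+e_i\cdot e_j\cdot F(e_i,e_j)\Big)\Phi,\Phi\Big\rangle.
\]
Each operator in the sum is self-adjoint and non-negative. Therefore $\nabla\Phi=0$, and each of these operators annihilates $\Phi$. Multiplying by $e_i\cdot e_j$ gives the assertion.
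\end{proof}

\begin{Corollary}\label{round}
The function $\rho$ is constant, and $g$ has constant sectional curvature $\rho$.
\end{Corollary}

\begin{proof}
Let $\mathrm{Rm}$ be the curvature operator of $g$, normalized to be the identity on the unit sphere. The curvature of $S$ sends $\omega$ to Clifford multiplication by $-\frac12\mathrm{Rm}(\omega)$. As $\Phi$ is parallel, it vanishes nowhere and is annihilated by the curvature of $S\otimes E$. So Proposition~\ref{parallel} shows that, at almost every point, the image of $\mathrm{Rm}-\rho\,\id$ lies in
\[
\mathfrak a=\{\alpha\in\Lambda^2T_xM:\alpha\cdot\Phi=0\}.
\]
Let $\alpha\in\mathfrak a$, and let $\omega$ be any bivector. Since $F(\omega)$ commutes with Clifford multiplication, we obtain
\[
\tfrac12\rho\,\alpha\cdot\omega\cdot\Phi=\alpha\cdot F(\omega)\Phi=F(\omega)(\alpha\cdot\Phi)=0.
\]
We also have $\omega\cdot\alpha\cdot\Phi=0$. Hence $\mathfrak a$ is an ideal in $\Lambda^2T_xM\cong\mathfrak{so}(n)$. It is a proper ideal because $e_1\cdot e_2$ is invertible.

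If $n\neq4$, it follows that $\mathfrak a=0$. If $n=4$, Lemma~\ref{kernel} allows us to take $\Phi$ of either chirality, by choosing $\E$ accordingly. Then $\mathfrak a$ is the summand $\Lambda^\pm$ which acts trivially on that chirality. Using both choices, we see that the image of $\mathrm{Rm}-\rho\,\id$ lies in $\Lambda^+\cap\Lambda^-=0$.

In all cases $\mathrm{Rm}=\rho\,\id$, and $\rho$ is constant by Schur's lemma.
\end{proof}

\section{Proof of Theorem~\ref{thmB}: rigidity of the map}\label{sec3}

Condition \eqref{hyp} is invariant under scaling of $g$. By Corollary~\ref{round}, we may assume that $\rho=1$ and that $M$ is covered by the unit sphere. The lift of $f$ to this cover has non-zero degree and satisfies \eqref{hyp} for small discs. The proof of Lemma~\ref{mult} then gives \eqref{hyp} for all discs. If the lift is an isometry, the covering is trivial. We may therefore assume that $M=S^n$.

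\subsection{The image of a great 2-sphere}

Fix a great $2$-sphere $\Sigma\subset M$, and write $|B|$ for the area of a set $B\subset\Sigma$. Choose geodesic triangulations $\T_j$ of $\Sigma$, each refining the previous one, with mesh less than $r_0$ and tending to $0$. A \emph{polygonal disc} is a closed disc in $\Sigma$ bounded by a simple edge path of some $\T_k$.

We carry out the construction of Section~\ref{sec2} with sets $W_j$ that contain the vertices of $\T_j$. Then $\T_j$ is a subcomplex of $K(W_j)$, and $\kappa$ maps it to $\Sigma$ by a bi-Lipschitz homeomorphism. So we may regard $\psi_j$ as a Lipschitz map from $\Sigma$ to $S^n$. These maps converge uniformly to $f|_\Sigma$. All limits below are taken along the subsequence chosen in Section~\ref{sec2}.

\begin{Lemma}\label{fill}
Let $D$ be a polygonal disc. If $u_j\colon D\to S^n$ are Lipschitz maps with $u_j=\psi_j$ on $\partial D$, then
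\[
\liminf_{j\to\infty}\Area(u_j)\geq\min\{|D|,4\pi-|D|\}.
\]
\end{Lemma}

\begin{proof}
The holonomy of $S$ around $\partial D$ is $\exp(\pm\frac12|D|\,e_1\cdot e_2)$, where $e_1,e_2$ is an orthonormal basis tangent to $\Sigma$. Its eigenvalues are $e^{\pm i|D|/2}$. Since $S\otimes E$ has a non-zero parallel section, one of these numbers is an eigenvalue of the holonomy of $A$ around $\partial D$. The assertion now follows from $(*)$, \eqref{Fbound}, and Lemma~\ref{stokes}.
\end{proof}

\begin{Lemma}\label{measure}
For each triangle $\Delta$ of each $\T_k$, we have $\Area(\psi_j|_\Delta)\to|\Delta|$. In particular, the measures $B\mapsto\Area(\psi_j|_B)$ converge weakly to the area measure of $\Sigma$. Moreover, if $Y\subset S^n$ is compact and $\HH^2(Y)=0$, then $|\Sigma\cap f^{-1}(Y)|=0$.
\end{Lemma}

\begin{proof}
We sum property (i) over the triangles of $\T_j$ in $\Delta$. Using Lemmas~\ref{fill} and~\ref{mult}, we obtain
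\begin{align*}
|\Delta|&\leq\liminf_{j\to\infty}\Area(\psi_j|_\Delta)\leq\limsup_{j\to\infty}\Area(\psi_j|_\Delta)\\
&\leq\mu(f|_\Delta)=\mu\big(f|_{\Delta\setminus f^{-1}(Y)}\big)\leq|\Delta\setminus f^{-1}(Y)|.
\end{align*}
So equality holds throughout, and all assertions follow.
\end{proof}

\begin{Lemma}\label{cover}
For each $y\in S^n$, there is a decomposition $\Sigma=\Omega\cup D_1\cup\dots\cup D_m$ into sets with disjoint interiors, where $\Omega$ is a union of triangles of some $\T_l$ with $y\notin f(\Omega)$, and each $D_i$ is a polygonal disc with $\partial D_i\subset\Omega$ and $|D_i|<2\pi$.
\end{Lemma}

\begin{proof}
The set $Z=\Sigma\cap f^{-1}(y)$ is compact, and $|Z|=0$ by Lemma~\ref{measure}. Let $G$ be a component of $\Sigma\setminus Z$, and fix a triangle $\Delta\subset G$ of some $\T_k$. For $l\geq k$, consider the triangles of $\T_l$ that can be reached from $\Delta$ by crossing edges, using only triangles disjoint from $Z$. Let $\Omega_l\subset G$ be their union. Each compact subset of $G$ lies in $\Omega_l$ for large $l$.

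Group the remaining triangles into edge-connected components. If $D$ is one of them, then $D$ and its complement are both connected in the dual graph. By the duality between minimal cuts and cycles in planar graphs, $D$ is a polygonal disc. Each edge of $\partial D$ separates a triangle of $\Omega_l$ from a triangle that meets $Z$. Thus $\partial D\subset\Omega_l$, and $\partial D$ lies in any given neighborhood of $Z$ once $l$ is large.

We claim that $G=\Sigma\setminus Z$. Otherwise, another component contains a triangle $\Delta'$ of some $\T_{k'}$. For large $l$, one of the discs $D$ contains $\Delta'$, and so
\[
\min\{|D|,4\pi-|D|\}\geq a_0:=\min\{|\Delta|,|\Delta'|\}.
\]
Let $r>0$ be small, and choose $l$ so large that $f(\partial D)\subset B(y,r)$. In polar coordinates around $y$, define $\Theta\colon S^n\to S^n$ by replacing the radius $s$ with $\min\{s,(6r-2s)_+\}$. This map is $2$-Lipschitz, equals the identity on $B(y,2r)$, and is constant outside $B(y,3r)$. For large $j$, we have $\Theta\circ\psi_j=\psi_j$ on $\partial D$. Lemmas~\ref{fill} and~\ref{measure} give
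\[
a_0\leq\liminf_{j\to\infty}\Area(\Theta\circ\psi_j|_D)\leq4\,\big|\Sigma\cap f^{-1}\big(\overline B(y,4r)\big)\big|.
\]
As $r\to0$, the right-hand side tends to $4|Z|=0$. This contradiction proves the claim.

It follows that $|G|=4\pi$. Hence $|\Omega_l|>2\pi$ for large $l$, and we take $\Omega=\Omega_l$.
\end{proof}

\begin{Proposition}\label{great}
The set $f(\Sigma)$ is contained in a great $2$-sphere.
\end{Proposition}

\begin{proof}
After passing to a subsequence, the varifolds $(\psi_j)_\#\Sigma$ converge to a $2$-varifold $V$ in $S^n$. By Lemma~\ref{measure}, its weight $\|V\|$ is the push-forward of the area measure of $\Sigma$ under $f$. So $V$ has mass $4\pi$, and its support is $f(\Sigma)$.

We first show that $V$ is stationary in $S^n$. Fix $y\in S^n$ and a decomposition as in Lemma~\ref{cover}. Let $X$ be a smooth vector field whose support is disjoint from $f(\Omega)$, and let $\Theta_s$ be its flow. For large $j$, we have $\Theta_s\circ\psi_j=\psi_j$ on $\Omega$. We apply Lemma~\ref{fill} on each $D_i$ and Lemma~\ref{measure} on $\Omega$. This shows that $(\Theta_s)_\#V$ has mass at least $|\Omega|+\sum_i|D_i|=4\pi$ for every $s$. Hence $\delta V(X)=0$. This applies to all $X$ supported near $y$, and a partition of unity gives $\delta V=0$.

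Next, we derive the monotonicity formula. Fix $y\in S^n\subset\R^{n+1}$, and put $u(x)=\langle x,y\rangle$. For a $2$-plane $P\subset T_xS^n$, let $b(x,P)$ be the squared distance from $y$ to the linear span of $x$ and $P$. For a function $\beta$, we have
\[
\operatorname{div}_P\big(\beta(u)\nabla u\big)=\beta'(u)\,(1-u^2-b)-2u\,\beta(u).
\]
Take $\beta(u)=1/\max\{1-u,s\}$, where $s>0$ satisfies $\|V\|(\{1-u=s\})=0$. Stationarity yields
\[
\frac2s\int_{\{1-u<s\}}u\,d\|V\|=\|V\|(\{1-u>s\})-\int_{\{1-u>s\}}\frac{b}{(1-u)^2}\,dV.
\]
Note that $2(1-u)=|x-y|^2$. Letting $s\to0$, we see that $\|V\|$ has no atom at $y$, and that its density $\theta(y)$ exists and is given by
\begin{equation}\label{density}
\theta(y)=1-\frac1{4\pi}\int\frac b{(1-u)^2}\,dV\leq1.
\end{equation}

By Lemma~\ref{mult}, we have $\HH^2(f(\Sigma))\leq4\pi$. Since the support of $\|V\|$ has finite $\HH^2$-measure, $\theta>0$ holds $\|V\|$-almost everywhere \cite[2.10.19]{Fe}. Viewed in $\R^{n+1}$, the varifold $V$ has bounded mean curvature. By Allard's rectifiability theorem, a varifold with bounded first variation and almost everywhere positive density is rectifiable \cite[Theorem~42.4]{Si}. Therefore,
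\[
4\pi=\int_{f(\Sigma)}\theta\,d\HH^2\leq\HH^2(f(\Sigma))\leq4\pi.
\]
So $\theta=1$ holds $\|V\|$-almost everywhere, and in particular on a countable dense subset $Y$ of $f(\Sigma)$. By \eqref{density}, each $y\in Y$ lies in the span of $x$ and $P$ for $V$-almost every $(x,P)$. We can choose a single pair $(x,P)$ that works for all $y\in Y$. The assertion follows.
\end{proof}

\subsection{Completion of the proof}

Lemma~\ref{measure} and Proposition~\ref{great} hold for every great $2$-sphere. We record what is needed from here on:
\begin{itemize}
\item[(a)] Each great $2$-sphere is mapped into a great $2$-sphere.
\item[(b)] No non-empty open subset of a great $2$-sphere is mapped into a great circle.
\item[(c)] The map $f$ is surjective, since its degree is non-zero.
\end{itemize}

Let $c$ be a great circle. The great $2$-spheres containing $c$ cover $S^n$. As $n>2$, property (c) shows that they cannot all be mapped into the same great $2$-sphere. By (a), the set $f(c)$ lies in two different great $2$-spheres, and hence in a great circle.

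We claim that $f(x')=\pm f(x)$ implies $x'=\pm x$. Suppose not, and let $\Sigma$ be a great $2$-sphere through $x$ and $x'$. Let $O$ be the set of all $z\in\Sigma$ which do not lie on the great circle through $x$ and $x'$ and which satisfy $f(z)\neq\pm f(x)$. This set is open in $\Sigma$, and it is non-empty by (b). For $z\in O$, let $c(z)$ be the great circle through $f(x)$ and $f(z)$. Then $c(z)$ is constant on the intersection of $O$ with any great circle through $x$ or through $x'$. These two families of circles form local coordinates on $O$. So $c(z)$ is locally constant, which contradicts (b). This proves the claim.

If $z\neq\pm x$, then $x$, $-x$, and $z$ lie on a great circle. Hence $f(-x)$ lies on the great circle through $f(x)$ and $f(z)$. By (c), it follows that $f(-x)=\pm f(x)$.

Consequently, $f$ induces a continuous bijection of $\R P^n$ which maps lines into lines. It maps lines onto lines, because a continuous injection of a circle into a circle is surjective. By the fundamental theorem of projective geometry and the continuity of $f$, there is a matrix $L\in\mathrm{GL}(n+1,\R)$ with $f(x)=Lx/|Lx|$.

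In particular, $f$ is a diffeomorphism, and \eqref{hyp} implies $\|\Lambda^2df\|\leq1$. Let $\lambda_0\leq\dots\leq\lambda_n$ be the singular values of $L$. At a unit vector $x$ with $|Lx|=\lambda_0$, the singular values of $df$ are $\lambda_1/\lambda_0,\dots,\lambda_n/\lambda_0$. These are all at least $1$, and the product of any two is at most $1$. So $L$ is a multiple of an orthogonal matrix, and $f$ is an isometry. This completes the proof of Theorem~\ref{thmB}.

\appendix

\section{Holonomy and area}

We recall a standard estimate for the holonomy around the boundary of a disc.

\begin{Lemma}\label{stokes}
Consider a Hermitian bundle over $S^n$ with a unitary connection whose curvature satisfies $\|F(v,w)\|\leq\frac12|v\wedge w|$. Let $u$ be a Lipschitz map from a closed disc to $S^n$, and let $U$ be the holonomy along its boundary. Then each eigenvalue of $U$ has the form $e^{i\alpha}$ with $|\alpha|\leq\frac12\Area(u)$. In particular, $\|U-1\|\leq\frac12\Area(u)$.
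\end{Lemma}

\begin{proof}
Suppose first that $u$ is smooth. Sweep out the disc by loops $\tau\mapsto\gamma(s,\tau)$ based at a boundary point, starting with the constant loop and ending with the boundary. The holonomy $U(s)$ along $v(s,\cdot)=u\circ\gamma(s,\cdot)$ satisfies
\[
\|U'(s)\|\leq\int\|F(\partial_sv,\partial_\tau v)\|\,d\tau.
\]
The eigenvalues of $U(s)$ start at $1$ and move along the unit circle with speed at most $\|U'(s)\|$. Integration in $s$ gives the assertion.

If $u$ is Lipschitz, extend it to a collar so that it is constant in the radial direction. This adds no area. Then mollify and project to $S^n$. The areas converge. On a circle inside the collar, the maps converge in $W^{1,1}$, so the holonomies converge as well.
\end{proof}

\section{Simultaneous approximation on two-dimensional complexes}\label{appB}

The result of this appendix is closely related to Federer's work on Lebesgue area \cite{Fe55}, and its proof uses a cubical deformation in the manner of Federer and Fleming \cite{FF}. We need the sharp bound on all faces simultaneously, so we give a complete argument. We begin with a fact that goes back to Rad\'o \cite{Ra}.

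\begin{Lemma}\label{rado}
Let $O\subset\R^2$ be open, and let $u\colon O\to\R^2$ be continuous. There are only countably many $z\in\R^2$ such that $u^{-1}(z)$ has an isolated point at which the local degree $k$ satisfies $|k|\geq2$.
\end{Lemma}

\begin{proof}
Let $x$ be such a point. Choose a closed disc $D\subset O$ with $x$ in its interior and $D\cap u^{-1}(z)=\{x\}$. Then choose an open disc $D'\ni z$ which is disjoint from $u(\partial D)$. We may assume that both discs have rational centers and radii. The loop $u|_{\partial D}$ winds $k$ times around $D'$. It suffices to show that the pair $(D,D')$ determines $z$.

Suppose that $z_1\neq z_2$ give the same pair, and let $x_1,x_2\in D$ be their preimages. The group $\pi_1(\R^2\setminus\{z_1,z_2\})$ is free on meridians $\alpha$ and $\beta$, with $\alpha\beta$ represented by $\partial D'$. The class of $u|_{\partial D}$ is conjugate to $(\alpha\beta)^k$. On the other hand, $\partial D$ is a product of conjugates of small loops around $x_1$ and $x_2$. The images of these loops are conjugate to $\alpha^k$ and $\beta^k$. Hence $(\alpha\beta)^k$ is trivial in the free product $\mathbb Z/k*\mathbb Z/k$. For $|k|\geq2$, the element $\alpha\beta$ has infinite order in this group, a contradiction.
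\end{proof}

\begin{Theorem}\label{approx}
Let $K$ be a finite simplicial complex of dimension at most $2$, and let $\varphi\colon K\to S^n$ be continuous. Assume that each edge has an $\HH^2$-null image and that $\mu(\varphi|_\sigma)<\infty$ for each face $\sigma$. Then for every $\eta>0$ there is a Lipschitz map $\psi\colon K\to S^n$ which is uniformly $\eta$-close to $\varphi$ and satisfies
\[
\Area(\psi|_\sigma)\leq\mu(\varphi|_\sigma)+\eta
\]
for every face $\sigma$.
\end{Theorem}

\begin{proof}
We work in $\R^q\supset S^n$, where $q=n+1$. In this proof, $C$ depends only on $q$. For a two-element set $I\subset\{1,\dots,q\}$, let $\pi_I\colon\R^q\to\R^2$ be the corresponding coordinate projection. Put $N_\sigma(y)=\#(\sigma\cap\varphi^{-1}(y))$.

The compact set $B=\varphi(K)$ has finite $\HH^2$-measure. It therefore splits into a countably $2$-rectifiable Borel set $B_r$ and a purely $2$-unrectifiable Borel set $B_u$. By the Besicovitch--Federer theorem \cite[Theorem~18.1]{Ma}, the orthogonal projection of $B_u$ to almost every $2$-plane is a null set. After rotating the coordinates, we may assume that $\pi_I(B_u)$ is null for every $I$.

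Let $\tau(y)$ be a unit bivector spanning the approximate tangent plane of $B_r$ at $y$, and let $\tau_I(y)$ be its coordinates. For a continuous function $w\geq0$ on $\R^q$, the area formula gives
\begin{equation}\label{areaformula}
\int_{\R^2}\ \sum_{x\in\sigma,\ \pi_I\varphi(x)=z}w(\varphi(x))\,dz=\int_{B_r}N_\sigma\,w\,|\tau_I|\,d\HH^2<\infty.
\end{equation}

\emph{Step 1: a flattening map.} Fix $\delta>0$. We can find finitely many disjoint compact sets $B_k\subset B_r$ with the following properties. First, the integral of $\sum_\sigma N_\sigma$ over $B_r\setminus\bigcup_kB_k$ is less than $\delta$. Second, $B_k$ lies in the image of a $C^1$ map $\gamma_k\colon\R^2\to\R^q$ with $\pi_{I_k}\circ\gamma_k=\id$ and $\|d\gamma_k\|\leq C$, and $\tau$ is tangent to this image along $B_k$. To obtain these sets, cover almost all of $B_r$ by countably many $C^1$ surfaces. Near each point, write the surface as a graph over the coordinate plane for which $|\tau_I|$ is largest, and then use inner regularity.

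Choose $s\in(0,\delta)$ so that the $s$-neighborhoods of the sets $B_k$ are disjoint. Let $\zeta_k$ be a smooth cutoff function supported in the $s$-neighborhood of $B_k$, equal to $1$ near $B_k$, with $|d\zeta_k|\leq C/s$. Define
\[
G(y)=y+\sum_k\zeta_k(y)\big(\gamma_k(\pi_{I_k}y)-y\big).
\]
On the support of $\zeta_k$, we have $|\gamma_k(\pi_{I_k}y)-y|\leq Cs$. Hence $|G-\id|\leq C\delta$ and $\|dG\|\leq C$.

For $I=\{i,j\}$, put $w_I=|\partial_iG\wedge\partial_jG|$. Near $B_k$, we have $G=\gamma_k\circ\pi_{I_k}$. It follows that on $B_k$ we have $w_I=0$ for $I\neq I_k$, and $w_{I_k}=1/|\tau_{I_k}|$. Therefore,
\begin{equation}\label{sharp}
\sum_I\int_{B_r}N_\sigma\,w_I\,|\tau_I|\,d\HH^2\leq\mu(\varphi|_\sigma)+C\delta.
\end{equation}

\emph{Step 2: choice of a grid.} For $\ell>0$ and $a\in[0,\ell]^q$, consider the cubical grid with vertex set $a+\ell\,\mathbb Z^q$. We say that the $i$-th coordinate of $y\in\R^q$ is \emph{central} if $y_i\in a_i+\ell(\mathbb Z+\frac12)$. Let $\Gamma$ be the set of points with at least two central coordinates, and let $X=\varphi^{-1}(\Gamma)$. For almost every $a$, the following statements hold:
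\begin{itemize}
\item The set $X$ is finite and disjoint from the $1$-skeleton of $K$. This follows from \eqref{areaformula} with $w=1$ and the assumption on the edges.
\item For each $x\in X$, the set $I(x)$ of central coordinates of $\varphi(x)$ has exactly two elements. Indeed, $\HH^3(B)=0$.
\item For each $x\in X$, the local degree of $\pi_{I(x)}\circ\varphi$ at $x$ is $0$ or $\pm1$. This follows from Lemma~\ref{rado}.
\end{itemize}

For an integrable function on $\R^2$, the Riemann sums over a translate of $\ell\,\mathbb Z^2$ converge to the integral as $\ell\to0$, in the mean over all translates. This is clear for compactly supported continuous functions, and it follows in general by approximation in $L^1$. We apply this to the finitely many integrands on the left of \eqref{areaformula}, with $w=w_I$ and with $w=1$. In view of \eqref{sharp}, for each sufficiently small $\ell$ we can choose $a$ so that the three statements above hold and
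\begin{equation}\label{count}
\begin{aligned}
\ell^2\sum_{x\in X\cap\sigma}w_{I(x)}(\varphi(x))&\leq\mu(\varphi|_\sigma)+C\delta,\\
\ell^2\,\#(X\cap\sigma)&\leq C\mu(\varphi|_\sigma)+1
\end{aligned}
\end{equation}
for all faces $\sigma$.

\emph{Step 3: deformation into the grid.} Let $Y$ be the $1$-skeleton of the grid. We define a continuous map $r\colon\R^q\setminus\Gamma\to Y$ which moves points by at most $C\ell$. To describe it, normalize $a=0$ and $\ell=1$. Put $d_i=\operatorname{dist}(y_i,\mathbb Z)$, and let $d<\frac12$ be the second largest of the numbers $d_1,\dots,d_q$. We obtain $r(y)$ by moving each $y_i$ towards the nearest integer, until its distance from that integer is $(d_i-d)_+/(1-2d)$.

Let $x\in X$. On a neighborhood of $\varphi(x)$, minus $\Gamma$, the map $r$ takes values in the boundary of a square $Q_x$ of the grid parallel to the $I(x)$-plane. There it equals the orthogonal projection to the plane of $Q_x$, followed by radial projection from the center of $Q_x$.

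Choose disjoint small triangles $D_x$ around the points $x\in X$, contained in the interiors of the faces. We require that $\varphi(D_x)$ lies in the neighborhood just described and has diameter at most $\ell$. On the complement of their interiors, $r\circ\varphi$ is a continuous map to $Y$. It maps $\partial D_x$ to $\partial Q_x$ with degree $0$ or $\pm1$. By simplicial approximation, there is a Lipschitz map $\psi_0$ to $Y$ with the same property which is $C\ell$-close to $\varphi$. Its area is zero.

We extend $\psi_0$ over each $D_x$. On a collar of $\partial D_x$, we use a Lipschitz homotopy within $\partial Q_x$ which ends at a constant loop or at a bi-Lipschitz parametrization of $\partial Q_x$. On the rest of $D_x$, we use a constant map or a bi-Lipschitz homeomorphism onto $Q_x$, respectively. The resulting map $\psi_0\colon K\to\R^q$ is Lipschitz and $C\ell$-close to $\varphi$. It satisfies
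\[
\Area(G\circ\psi_0|_\sigma)\leq\sum_{x\in X\cap\sigma}\int_{Q_x}w_{I(x)}.
\]
The functions $w_I$ are uniformly continuous near $B$, and they do not depend on $\ell$. By \eqref{count}, the right-hand side is at most $\mu(\varphi|_\sigma)+C\delta$ if $\ell<\delta$ is sufficiently small.

Finally, let $\psi=(G\circ\psi_0)/|G\circ\psi_0|$. Then $\psi$ is $C\delta$-close to $\varphi$, and the radial projection increases areas by a factor of at most $1+C\delta$. Choosing $\delta$ small completes the proof.
\end{proof}

\end{document}
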